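# Coarse tree-width duality, and dimension one for graphs with no fat grid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Albrechtsen and Davies disproved the coarse grid conjecture. We prove two weakenings of it that they left open. First, a graph that is not quasi-isometric to a graph of small tree-width contains many far-apart connected sets, no two of which are separated by a few small balls. This also proves the conjecture of Abrishami et al. that coarse balanced separators yield coarse tree-decompositions. Second, graphs excluding a planar graph as a fat minor have Assouad–Nagata dimension at most 1, which proves a conjecture of Georgakopoulos and Papasoglu. Both results come from one elementary decomposition.

## 1. Introduction

Graphs are finite unless stated otherwise. Connected sets are nonempty, and distances and diameters are measured in the whole graph $G$. A set is *$(k,r)$-coverable* if it lies in a union of $k$ balls of radius $r$.

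A *$K$-fat model* of $H$ assigns a connected set of vertices of $G$ to each vertex and each edge of $H$. The set of an edge must meet the sets of its two ends, and all other pairs of sets must be at distance at least $K$. If such a model exists, $H$ is a *$K$-fat minor* of $G$. Shrinking the edge sets to paths gives the usual definition.

Georgakopoulos and Papasoglu [11] conjectured that graphs excluding a grid as a fat minor are quasi-isometric to graphs of bounded tree-width. Albrechtsen and Davies [3] disproved this. That leaves two questions: what does obstruct bounded coarse tree-width, and what does excluding a fat grid imply?

### Duality

**Theorem 1.** *Let $n\ge2$, $m,K\ge1$ and $r\ge0$ be integers. Every graph has at least one of the following:*

* *(a) $n$ connected sets, pairwise at distance greater than $K$, such that for no two of them does an $(m,r)$-coverable set meet all paths between them;*
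* *(b) a tree-decomposition whose bags are $(2^nm,\ r+2\cdot3^nK)$-coverable.*

Nguyen, Scott and Seymour [14] and Hickingbotham [12] proved that a graph with a tree-decomposition into $(k,R)$-coverable bags is quasi-isometric to a graph of bounded tree-width, with all constants depending only on $k$ and $R$. So Theorem 1 proves Conjecture 7.4 of [3].

A graph *has $(k,r)$-balanced separators* if, for every nonnegative vertex weighting, deleting some $(k,r)$-coverable set leaves no component with more than half the total weight.

**Corollary 2.** *If $k,r\ge1$ and $G$ has $(k,r)$-balanced separators, then $G$ has a tree-decomposition whose bags are $(2^{2k+1}k,\ 3^{2k+3}r)$-coverable.*

Bounds depending only on $k$ and $r$ were conjectured by Abrishami, Czyżewska, Kluk, Pilipczuk, Pilipczuk and Rzążewski [1]; see also [10, Conjecture 1.2]. They proved this for graphs of bounded doubling dimension. For general graphs, either the number of balls or their radius in [1] grows with $|V(G)|$.

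### Dimension

An *$r$-chain* is a sequence of vertices in which consecutive terms are at distance at most $r$. The *$r$-components* of a set are its classes under being joined by an $r$-chain within the set.

A graph class has *asymptotic dimension* at most $n$ if, for some function $f$ and all $r$, its members have $(n+1)$-colourings whose monochromatic $r$-components have diameter at most $f(r)$. If $f$ can be taken linear, the class has *Assouad–Nagata dimension* at most $n$.

**Theorem 3.** *For every planar graph $H$ there is a constant $c$ such that, for all integers $r\ge K\ge1$, every finite or locally finite graph with no $K$-fat $H$ minor has a 2-colouring whose monochromatic $r$-components have diameter at most $cr$. In particular, these graphs have Assouad–Nagata dimension at most 1.*

Asymptotic dimension at most 1 was conjectured in [11]; see [3, §1]. The theorem is sharp: paths have dimension 1, and if $H$ is not planar then the class contains all grids, which have dimension 2.

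The best previous bound for general planar $H$ was $2^{|V(H)|}-1$, proved for all $H$ by Hickingbotham, Illingworth, Micek and Walczak [13]. Dimension 1 was known for special $H$, including trees [15], $K_4$ [5], $K_{2,t}$ [4] and disjoint unions of cycles [2]. In each of those cases the graphs are quasi-isometric to graphs of bounded tree-width, which by [3] fails in general. For ordinary excluded planar minors, asymptotic dimension 1 is due to Bonamy et al. [9].

### Method

The classical construction of a tree-decomposition repeatedly splits a region with small boundary. In the coarse setting, the radii of the balls covering the boundary grow as it proceeds. We instead attach the boundary to a stack of large connected sets, kept apart at geometrically decreasing scales. When a region is separated from one of these sets, that set absorbs all later ones and its old boundary is forgotten. Each part of the boundary is then enlarged only boundedly often.

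This is inspired by the pursuit and separator arguments of Andreae [7] and of Alon, Seymour and Thomas [6]. For Theorem 3 we also use the union argument for asymptotic dimension [8] and layering in the spirit of [9]. The proofs use only textbook results.

**Notation.** Let $N_s(X)=\{v:d(v,X)\le s\}$. Let $\partial W$ be the set of vertices of $W$ with a neighbour outside $W$. Components of a set are those of the subgraph it induces. All statements reduce to connected graphs, so we assume that $G$ is connected.

## 2. Sweeps

Fix integers $t,\kappa\ge1$ and put $\mu_j=3^{t-j}\kappa$ for $1\le j\le t$. For a tuple $(W;B_1,\dots,B_k)$ of connected sets with $0\le k\le t$, write
$$A_j=W\cap N_{2\mu_j}(B_j),\qquad \Omega_j=\{v: d(v,B_i)>\mu_i-2\mu_j\text{ for all }i<j\}.$$
The tuple is a *state*, with *region* $W$ and *level* $k$, if:

* **(S1)** $d(W,B_j)>\mu_j$ for all $j$, and $d(W,B_k)=\mu_k+1$ if $k\ge1$;
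* **(S2)** every vertex of $\partial W$ is at distance exactly $\mu_j+1$ from $B_j$ for some $j$;
* **(S3)** $B_j\subseteq\Omega_j$ for all $j$, and for $j<k$ the sets $B_j$ and $B_{j+1}$ lie in one component of $\Omega_j\setminus W$.

The *initial state* has region $V(G)$ and level 0. In every state,
$$\Omega_1\supseteq\Omega_2\supseteq\cdots,\qquad N_{2\mu_j}(W)\subseteq\Omega_j,\qquad \partial W\subseteq A_1\cup\dots\cup A_k.$$
Also $W,B_1,\dots,B_k$ are pairwise at distance greater than $\kappa$, because $\mu_i-2\mu_j\ge\kappa$ for $i<j$.

There are two kinds of move. Each is specified by a subset of $W$, called its *seed*, and produces a possibly empty family of successors.

**Push.** Suppose $k<t$. The seed is a connected set $P\subseteq W$, with $d(P,B_k)=\mu_k+1$ if $k\ge1$. The successors are $(W';B_1,\dots,B_k,P)$, where $W'$ ranges over the components of $W\setminus N_{\mu_{k+1}}(P)$.

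**Cut.** The seed is a set $S\subseteq W$ such that each component $C$ of $W\setminus S$ has an index $j\le k$ with
$$C\cap A_j=\varnothing,\quad\text{and every component of }W\setminus C\text{ meets }A_j.\tag{1}$$
For each $C$ fix such a $j$, and let $B'$ be the component of $\Omega_j\setminus C$ containing $B_j$. The successors arising from $C$ are $(W';B_1,\dots,B_{j-1},B')$, where $W'$ ranges over the components of $C\setminus N_{\mu_j}(B')$.

**Lemma 4.** *Every successor is a state with a strictly smaller region.*

*Proof.* Consider a push. Since $W$ is connected, $W'$ has a neighbour in the nonempty set removed from $W$. This gives (S1). A vertex of $\partial W'$ lies in $\partial W$ or is adjacent to the removed set, which gives (S2). Finally, $P\subseteq W\subseteq\Omega_{k+1}$. If $k\ge1$, a shortest $P$–$B_k$ path lies in $N_{2\mu_k}(W)\subseteq\Omega_k$ and meets $W$ only in $P$. This gives (S3).

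Consider a cut, with $C,j,B'$ as above. By (S3), $B'$ contains $B_j,\dots,B_k$. A shortest path from a vertex of $A_j$ to $B_j$ lies in $N_{2\mu_j}(W)\subseteq\Omega_j$. It also lies in $N_{2\mu_j}(B_j)$, which misses $C$. Hence $A_j\subseteq B'$, and so $W\setminus C\subseteq B'$ by (1).

Let $u\in\partial C$ with $d(u,B')>\mu_j$. Then $u$ has no neighbour in $W\setminus C$, so $u\in\partial W$ and $d(u,B_l)=\mu_l+1$ for some $l$. We have $l\ne j$ by (1). We cannot have $l>j$, as then $B_l\subseteq B'$ and $\mu_l+1\le\mu_j$. So $l<j$, and (S2) follows.

The set $C\cap N_{\mu_j}(B')$ is nonempty. If $C\ne W$, this holds because $W\setminus C\subseteq B'$. If $C=W$, then $A_j=\varnothing$, so $j<k$ and $d(C,B')\le\mu_k+1\le\mu_j$. Thus $W'\subsetneq W$, and (S1) follows as for a push. Condition (S3) holds because $B'$ is a connected subset of $\Omega_j\setminus W'$ containing $B_j$. ∎

A *sweep* is a rooted tree of states in which the root is the initial state, one move is made at each node, and the children of the node are the successors. By Lemma 4, any rule that supplies a move at every state reached produces a finite sweep.

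For a node $x$, let $W_x$ be its region and let $X_x$ be the set of vertices of $W_x$ lying in no child's region. The children's regions are the components of $W_x\setminus X_x$. Hence the sets $X_x$ partition $V(G)$, and incomparable nodes have disjoint, nonadjacent regions.

**Lemma 5.** *For every node $x$, the set $\partial W_x$ lies within distance $3\mu_1$ of the union of the seeds of at most $2^t-1$ proper ancestors of $x$. The set $X_x\cup N_1(\partial W_x)$ lies within distance $4\mu_1$ of a union of at most $2^t$ seeds.*

*Proof.* In the state at $x$, put
$$E_j=A_j\setminus\bigcup_{i<j}N_{\mu_i+3\mu_j}(B_i).$$
Since $\mu_i+3\mu_j\le2\mu_i$, each vertex of $A_j\setminus E_j$ lies in some $A_i$ with $i<j$. Therefore $\partial W\subseteq\bigcup_j E_j$. The first assertion thus follows from this claim:

> $E_j$ lies within distance $3\mu_j$ of the union of the seeds of at most $2^{t-j}$ proper ancestors of $x$.

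We prove the claim by induction down the tree. If a move leaves $B_1,\dots,B_j$ unchanged, then $E_j$ can only shrink. So we need only consider the last index of a successor. After a push, its set $E_{k+1}$ lies within distance $2\mu_{k+1}$ of the seed.

Consider a cut with $S,C,j,B'$ as above, and let $v$ belong to the new $E_j$. In the rest of the argument, $A_l,B_l,E_l$ refer to the old state. Since $B'$ misses $C$, some $u\in\partial C$ has $d(u,v)\le2\mu_j-1$. If $u$ has a neighbour in $S$, then $v\in N_{2\mu_j}(S)$.

Otherwise $u\in\partial W$, so $d(u,B_l)=\mu_l+1$ for some $l\ne j$. If $l<j$, then $d(v,B_l)\le\mu_l+2\mu_j$, contrary to the choice of $v$. So $u\in A_l$ for some $l>j$. Take the least such $l>j$.

Suppose $u\notin E_l$. Then $d(u,B_i)\le\mu_i+3\mu_l$ for some $i<l$, so $u\in A_i$. By (1) and the choice of $l$, we have $i<j$. But then
$$d(v,B_i)\le\mu_i+3\mu_l+2\mu_j\le\mu_i+3\mu_j,$$
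again contrary to the choice of $v$. Thus $u\in E_l$, and $v$ is within distance $2\mu_j+3\mu_l\le3\mu_j$ of the seeds used for $E_l$. In total we use at most $1+\sum_{l>j}2^{t-l}\le2^{t-j}$ seeds. This proves the claim.

For the second assertion, note that for either move, $X_x$ lies within distance $\mu_1$ of the union of $\partial W_x$ and the seed at $x$. ∎

## 3. Duality

*Proof of Theorem 1.* Suppose (a) fails. Take $t=n$ and $\kappa=K$. At a state of level less than $n$, push a single vertex, which is possible by (S1).

At a state of level $n$, the failure of (a) gives indices $i\ne j$ and a set $Z$ of at most $m$ vertices such that $N_r(Z)$ meets every $B_i$–$B_j$ path. Any $A_i$–$A_j$ path extends to a $B_i$–$B_j$ walk by adding at most $2\mu_1$ edges at each end. So $W\cap N_{r+2\mu_1}(Z)$ meets every $A_i$–$A_j$ path in $G[W]$. Let $S$ be a minimal subset of it with this property.

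We check that $S$ is the seed of a cut. A component $C$ of $W\setminus S$ misses one of $A_i,A_j$, say $A_j$. Since $W$ is connected, each component of $W\setminus C$ contains some $s\in S$. By minimality, some $A_i$–$A_j$ path in $G[W]$ meets $S$ only in $s$. Its part from $s$ to $A_j$ avoids $C$. This proves (1).

We obtain a sweep whose seeds are all $(m,r+2\mu_1)$-coverable. Give the node $x$ the bag
$$X_x\cup(N_1(W_x)\setminus W_x).$$
A vertex $v\in X_x$ occurs exactly in the bags of $x$ and of those descendants of $x$ whose regions contain a neighbour of $v$. These nodes form a subtree. The ends of any edge lie in sets $X_x,X_y$ with $x,y$ comparable, so both lie in the bag of the lower node.

Hence this is a tree-decomposition. By Lemma 5 its bags are $(2^nm,\ r+6\mu_1)$-coverable, and $6\mu_1=2\cdot3^nK$. ∎

*Proof of Corollary 2.* Apply Theorem 1 with $n=2k+1$, $m=k$ and $K=2r$. Suppose (a) holds, and put weight 1 on one vertex of each of the $n$ sets. A ball of radius $r$ meets at most one of the sets. So a $(k,r)$-coverable set misses at least $k+1$ of them, and by (a) these lie in a single component of its complement. That component has more than half the weight, a contradiction. Thus (b) holds, with radius $r+4\cdot3^{2k+1}r\le3^{2k+3}r$. ∎

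For any weighting, some bag of any tree-decomposition is a balanced separator. So the proof shows that three properties are equivalent up to a change of parameters: having coverable bags, having coverable balanced separators, and having no configuration (a).

## 4. Two ways to find a fat grid

We turn to Theorem 3. Every planar graph is a minor of a grid, and a $K$-fat model of a graph yields a $K$-fat model of each of its minors. So from now on $H$ is a square grid with $\nu\ge4$ vertices and $p<2\nu$ edges. Until the last step we consider only 3-fat minors.

By Ramsey's theorem, fix $h$ such that every 4-colouring of the triples of $\{1,\dots,h\}$ has a homogeneous set of size $3\nu$.

**Lemma 6.** *For every $R$ there is $m(R)\ge1$ with the following property. Let $T_1,\dots,T_h$ be connected sets, pairwise at distance greater than 12. Suppose that $\bigcap_aN_R(T_a)$ contains $m(R)$ vertices pairwise at distance greater than $2R+9$. Then $H$ is a 3-fat minor of $G$.*

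*Proof.* Let $\Gamma_j$ be the union of shortest paths from the $j$th of these vertices to the $h$ sets $T_a$, one path for each set. The sets $\Gamma_j$ are connected, have at most $\beta=hR+1$ vertices, meet every $T_a$, and are pairwise at distance greater than 9.

**Step 1: tidying the sets $T_a$.** Let $T$ be one of them. We claim that, given enough indices $j$, we can find an arbitrarily large set $I$ of indices, a set $T'\subseteq N_3(T)$, and a connected set $T(J)\subseteq T'$ for each nonempty interval $J$ of $I$, such that
$$T(J)\cap N_3(\Gamma_j)=\begin{cases}T'\cap N_3(\Gamma_j)\ne\varnothing&\text{if }j\in J,\\ \varnothing&\text{if }j\in I\setminus J.\end{cases}\tag{2}$$
The number of indices needed depends only on $|I|$ and $\beta$.

Put $C_j=T\cap N_3(\Gamma_j)$. Form a graph $T^*$ from $G[T]$ by making $T\cap N_3(z)$ a clique for each $z\in\bigcup_j\Gamma_j$. If $X$ is connected in $T^*$, then
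$$X^+=X\cup N_3\Big(X\cap\bigcup_jC_j\Big)$$
is connected in $G$. Moreover, $X^+\cap N_3(\Gamma_j)$ depends only on $X\cap C_j$, and is empty exactly when $X\cap C_j$ is. So it suffices to find $T^*$-connected sets $X(J)\subseteq X$ that satisfy (2) with $C_j$ in place of $N_3(\Gamma_j)$.

Fix $o\in T$, and let $P_j$ be a shortest $o$–$C_j$ path in $T^*$. Each $C_l$ is a union of at most $\beta$ cliques, so $|P_j\cap C_l|\le2\beta$. Let $b$ be large in terms of $\beta$ and the desired size of $I$.

Suppose first that every $P_j$ meets at most $b$ of the sets $C_l$. A digraph of outdegree at most $b$ is $(2b+1)$-colourable. So there is a large set $I$ with $P_j\cap C_l=\varnothing$ for all distinct $j,l\in I$. Take $X(J)=\bigcup_{j\in J}P_j$ and $X=X(I)$.

Otherwise some path meets more than $b$ of the sets $C_l$, each at most $2\beta$ times. The *span* of $C_l$ on a path is the least subpath containing all vertices of $C_l$ on that path. Among sufficiently many spans, either many are pairwise disjoint or many share a vertex $z$. In the latter case, all but at most one of the corresponding sets occur on both sides of $z$. We keep these sets and pass to one side of $z$, which lowers their maximum number of occurrences.

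After at most $2\beta$ such steps, we have a subpath $X$ with many disjoint spans. By the Erdős–Szekeres theorem, a large set $I$ of them occur along $X$ in increasing or decreasing order of index. Let $X(J)$ be the least subpath containing the spans indexed by $J$. This proves the claim.

Property (2) passes to subsets of $I$: for an interval of the subset, use the least interval of $I$ containing it. Applying the claim $h$ times, we obtain sets $T_a'$ and $T_a(J)$ for all $a$, with a common large $I$. The sets $T_a'$ are pairwise at distance greater than 6.

**Step 2: links.** Fix $j\in I$. The sets $\Lambda_a=\Gamma_j\cap N_3(T_a')$ are nonempty and disjoint. For each pair $\{a,b\}$, choose a shortest $\Lambda_a$–$\Lambda_b$ path in $G[\Gamma_j]$. Say that $c\notin\{a,b\}$ *blocks* $\{a,b\}$ at $j$ if this path meets $\Lambda_c$. In that case the path is strictly longer than those for $\{a,c\}$ and $\{b,c\}$. So in each triple, at most one element blocks the other two.

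Extend the chosen path to $T_a'$ and $T_b'$ by paths of length at most 3. Call the resulting connected set $L_j(a,b)$. It lies in $N_3(\Gamma_j)$, and it has the following properties:

* it meets $T_a(J)$ and $T_b(J)$ whenever $j\in J$;
* for $c\notin\{a,b\}$, it is at distance greater than 3 from $T_c(J)$, unless $j\in J$ and $c$ blocks $\{a,b\}$ at $j$;
* it is at distance greater than 3 from every link with a different index $j$.

By pigeonhole, keep $p$ indices with the same blocking relation, and rename them $1,\dots,p$ in order. By the choice of $h$, we can keep $3\nu$ of the sets $T_a$ and rename them $T_1,\dots,T_{3\nu}$, reversing their order if necessary, so that one of the following two cases holds.

**Case 1: only the middle element of a triple can block.** Give the grid vertex $(x,y)$ *height* $x+y$ and *position* $x-y$. The position of an edge is the average of the positions of its ends. Number the vertices $1,\dots,\nu$ by nondecreasing height, and the edges $1,\dots,p$ by nondecreasing position. Let $J_a$ be the interval of edges whose position is within $1/2$ of that of vertex $a$.

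Represent vertex $a$ by $T_a(J_a)$, and edge $j$ with ends $a<b$ by $L_j(a,b)$. Note that $j\in J_a\cap J_b$. If a vertex $c$ blocks $\{a,b\}$, then $a<c<b$, so $c$ has the same height as $a$ or $b$. Its position then differs from the position of that end by at least 2, so $j\notin J_c$. Hence this is a 3-fat model.

**Case 2: only the least element of a triple can block.** Number the vertices of $H$ by $2\nu+1,\dots,3\nu$ and its edges by $1,\dots,p$. Represent vertex $a$ by $T_a(\{1,\dots,p\})$, and edge $j$ with ends $a,b$ by
$$T_j(\{j\})\cup L_j(j,a)\cup L_j(j,b).$$
The three properties of links show that this is a 3-fat model. ∎

Put $t=h\nu^3$.

**Lemma 7.** *For every $\rho$ there are $M,L$ with the following property. Let $B_1,\dots,B_t$ be connected sets, pairwise at distance greater than 12. Suppose that for all $i<j$, the set $B_j\cap N_\rho(B_i)$ contains $M$ vertices pairwise at distance greater than $L$. Then $H$ is a 3-fat minor of $G$.*

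*Proof.* Put $R=\rho+3$, $L=4R+18$ and $M=2^tm(R)+t^2$. Call a vertex *crowded* if it is within distance $R$ of at least $h$ of the sets $B_i$. By Lemma 6, we may assume that the crowded vertices are covered by $2^tm(R)$ balls of radius $2R+9$.

A ball of this radius contains at most one of the $M$ vertices given for a pair $i<j$. So we can greedily choose uncrowded vertices $x_{ij}\in B_j\cap N_\rho(B_i)$, pairwise at distance greater than $2R+9$. Let $Q_{ij}$ be a shortest path from $x_{ij}$ to $B_i$. These paths are pairwise at distance greater than 3, and each is within distance 3 of fewer than $h$ of the sets $B_l$.

Choose a uniformly random set of $\nu$ indices. The expected number of triples of distinct chosen indices $i,j,l$ with $i<j$ and $d(Q_{ij},B_l)\le3$ is at most $\binom t2h(\nu/t)^3<1$. A choice with no such triple gives a 3-fat model of $K_\nu$, and hence of $H$. ∎

## 5. A sweep of a graph with no fat grid

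Assume now that $G$ has no 3-fat $H$ minor. Use $t=h\nu^3$ and $\kappa=12$ in Section 2, and take $M,L$ from Lemma 7 with $\rho=2\mu_1$. At each state, move as follows.

* If some $A_j$ does not contain $M$ vertices pairwise at distance greater than $L$, cut with seed $A_j$. Condition (1) holds because $W$ is connected. This seed is $(M,L)$-coverable.
* Otherwise choose $M$ such vertices in each $A_j$. Choose $v\in W$, with $d(v,B_k)=\mu_k+1$ if $k\ge1$. Push the set consisting of $v$ and a shortest path in $G[W]$ from $v$ to each chosen vertex.

In every state reached, $B_j\cap N_\rho(B_i)$ contains $M$ vertices pairwise at distance greater than $L$, for all $i<j$. Indeed, a push creates this property for the new set, and a cut only discards sets and enlarges one. By Lemma 7, the second alternative therefore never occurs at level $t-1$. So the rule defines a sweep, which we fix.

Two facts about pushed seeds will be used. The seed pushed at $x$ is a union of at most $tM$ shortest paths of $G[W_x]$. Seeds pushed at distinct comparable nodes are at distance greater than 12.

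### Colourable and enclosed sets

Let $r\ge1$. A set $Y$ is *$(r,D)$-colourable* if it has a 2-colouring whose monochromatic $r$-components have diameter at most $D$. It is *$(r,D)$-enclosed* if there is a set $\Sigma\subseteq V(G)$ such that

* every $r$-component of $\Sigma$ has diameter at most $D$, and
* every component of $G-\Sigma$ that meets $Y$ has diameter at most $D$.

Both properties pass to subsets.

**Lemma 8.** *Let "good" stand for either "colourable" or "enclosed".*

1. *If $Y$ is $(r,D)$-good and $Y'$ is $(D+2r,D')$-good, then $Y\cup Y'$ is $(r,D'+2D+2r)$-good.*
2. *If $Y$ is $(r+2s,D)$-good, then $N_s(Y)$ is $(r,D+2s)$-good.*
3. *A $(3r,D)$-enclosed set is $(r,D+2r)$-colourable.*
4. *A $(b,s)$-coverable set is $(r,b(2s+r))$-enclosed.*

*Proof.* For part 1, use the given colourings on $Y'$ and on $Y\setminus Y'$. In a monochromatic $r$-chain, each run of terms in $Y\setminus Y'$ has diameter at most $D$. So the terms in $Y'$ form a $(D+2r)$-chain, and the bound follows. For enclosures, apply the same argument to $\Sigma\cup\Sigma'$.

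For part 2, give each vertex the colour of a nearest vertex of $Y$, or replace $\Sigma$ by $N_s(\Sigma)$. For part 3, colour according to membership in $N_r(\Sigma)$. For part 4, take $\Sigma$ to be the set itself. ∎

A family of sets is *uniformly* colourable (or enclosed) if for every $r$ there is a $D$ such that all its members are $(r,D)$-colourable (or enclosed). Such bounds may depend on $H$ and on explicitly fixed parameters, but never on $G$ or on nodes of the sweep. By Lemma 8, both notions are preserved by unions of boundedly many sets and by neighbourhoods of bounded radius.

The next lemma encloses a shortest path of an induced subgraph, away from the boundary of that subgraph.

**Lemma 9.** *For all $r,s$ there is $D$ such that, if $P$ is a shortest path between its ends in a connected induced subgraph $G[U]$, then*
$$Y=N_s(P)\setminus N_D(V(G)\setminus U)$$
*is $(r,D)$-enclosed.*

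*Proof.* Let $d_U$ be the distance in $G[U]$ and let $p_0$ be an end of $P$. On $U$ define $f=d_U(\cdot,P)$ and $g=d_U(\cdot,p_0)$. Put $\ell_i=s+i(2r+13)$ for $1\le i\le h$, and
$$R=4(\ell_h+r),\quad m=m(R),\quad\Delta=2R+10,\quad w=(m+1)\Delta,\quad D=3(w+R).$$
Since $P$ is a shortest path, any $u,v$ with $f(u),f(v)\le R/4$ satisfy
$$|g(u)-g(v)|\le d_U(u,v)\le|g(u)-g(v)|+R.\tag{3}$$

For integers $a\ge0$ define the *window*
$$Q_a=\{v\in U:f(v)\le R/4,\ aw\le g(v)\le(a+1)w\}.$$
The windows cover $Y$ and have diameter at most $w+R$. Call a window *relevant* if it meets $Y$. Every vertex of a relevant window is at distance greater than $w$ from $V(G)\setminus U$. So distances up to $w$ from such a vertex agree in $G$ and $G[U]$.

Let *band $i$* be the set of $v\in U$ with $|f(v)-\ell_i|\le r$. We claim that for each relevant $Q_a$, some band $i(a)$ contains no path from $\{g\le aw+\Delta\}$ to $\{g\ge aw+m\Delta\}$.

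Otherwise, take a minimal such path $T_i$ in each band. These paths lie in $Q_a$ and are pairwise at distance greater than 12. Each takes all the $g$-values $aw+j\Delta$ for $1\le j\le m$. Choose one vertex of $T_1$ with each of these values. The chosen vertices are pairwise at distance at least $\Delta$, and by (3) they are within distance $R$ of every $T_i$. This contradicts Lemma 6 and proves the claim.

Let $\Sigma$ be the union, over relevant windows $Q_a$, of the sets
$$\{v\in Q_a: f(v)=\ell_{i(a)}\ \text{ or }\ g(v)\in\{aw,(a+1)w\}\}.$$
Since $f\le s$ on $Y$, each component of $G-\Sigma$ meeting $Y$ lies in one window.

Suppose an $r$-chain in $\Sigma$ runs from $\{g\le aw\}$ to $\{g\ge(a+1)w\}$. It has a run of terms with $aw<g<(a+1)w$ that starts with $g\le aw+r$ and ends with $g\ge(a+1)w-r$. Then $Q_a$ is relevant, and these terms have $f=\ell_{i(a)}$. Joining them by shortest paths gives a walk in band $i(a)$, contrary to the claim.

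So $g$ varies by less than $2w$ on each $r$-component of $\Sigma$. By (3), these components have diameter at most $D$. ∎

Near the boundary of its region, a pushed seed may have shortcuts through the rest of $G$, and Lemma 9 says nothing there. But that boundary is close to earlier seeds, and Lemma 6 stops this regress after $h$ steps.

**Lemma 10.** *The sets $\partial W_x\cup X_x$ are uniformly enclosed, and hence uniformly colourable.*

*Proof.* We prove the following by downward induction on $i=h,\dots,1$.

> For each fixed $s$, the sets $Y=N_s(P_1)\cap\dots\cap N_s(P_i)$, where $P_1,\dots,P_i$ are seeds pushed at distinct, pairwise comparable nodes, are uniformly enclosed.

For $i=h$, Lemma 6 shows that $Y$ is $(m(s),2s+9)$-coverable, so Lemma 8(4) applies.

Let $i<h$ and fix $r$. Let $y$ be the node closest to the root among the $i$ nodes. Its seed is a union of at most $tM$ shortest paths of $G[W_y]$. Apply Lemma 9 to these paths at successively larger scales, and combine the results by Lemma 8(1). This gives $D=D(r,s)$ such that $Y\setminus N_D(V(G)\setminus W_y)$ is $(r,D)$-enclosed.

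The rest of $Y$ lies in $N_{D+s}(\partial W_y)$. By Lemma 5, it is covered by fewer than $2^t$ sets $Y\cap N_{s'}(S)$, where $s'=D+s+3\mu_1$ and $S$ is the seed of a proper ancestor of $y$. If $S$ is the seed of a cut, this set is $(M,L+s')$-coverable. If $S$ was pushed, the induction hypothesis for $i+1$ and $s'$ applies. So the rest of $Y$ is $(D+2r,D')$-enclosed for some $D'=D'(r,s)$, and Lemma 8(1) completes the induction.

The case $i=1$ and Lemma 8(4) show that all seeds are uniformly enclosed. Now apply Lemmas 5 and 8. ∎

**Corollary 11.** *For every $r$ there is $D$ such that every region $W_y$ has a subset $W_y'$ with*
$$W_y\setminus N_D(\partial W_y)\subseteq W_y'\subseteq W_y\setminus N_{3r}(\partial W_y)$$
*for which every $3r$-component of $\partial W_y'$ has diameter at most $D$.*

*Proof.* Let $\Sigma$ witness that $N_{3r}(\partial W_y)$ is $(3r+2,D_0)$-enclosed, with $D_0=D_0(r)$. Obtain $W_y'$ from $W_y$ by removing $N_{3r}(\partial W_y)$ and all components of $G-\Sigma$ that meet it. Then $\partial W_y'\subseteq N_1(\Sigma)$, so $D=D_0+3r+2$ works. ∎

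## 6. Proof of Theorem 3

For a node $x$ of level $k$, let $\mathcal T_x$ be the maximal subtree rooted at $x$ in which all other nodes have level greater than $k$. Put
$$Z_x=\bigcup_{y\in\mathcal T_x}X_y.$$
Only the root has level 0, so for the root we have $Z_x=V(G)$.

**Lemma 12.** *The sets $Z_x$ are uniformly colourable.*

*Proof.* We use downward induction on the level $k$ of $x$. If the move at $x$ is a cut, then $Z_x=X_x$ and Lemma 10 applies. This covers level $t-1$. So suppose the move at $x$ is a push, and put $F=\partial W_x\cup X_x$.

**Generations.** Call the nodes of level $k+1$ in $\mathcal T_x$ *principal*. Then $Z_x$ is the union of $X_x$ and the sets $Z_y$ with $y$ principal. The *generation* of a principal node is its number of principal proper ancestors. For $v\in W_x\setminus X_x$, let $\gamma(v)$ be the largest generation of a principal node whose region contains $v$. For principal $y$, the function $\gamma$ equals the generation of $y$ on $Z_y$.

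If $y,z$ are principal and $z$ is a proper descendant of $y$, then
$$W_z\cap\partial W_y\subseteq\partial W_x.\tag{4}$$
To prove this, we may assume that their generations are consecutive. Then $z$ arises from a cut with index $k+1$, so $W_z$ is at distance greater than $2\mu_{k+1}$ from the set $B_{k+1}$ of $y$. By (S2), a vertex of $W_z\cap\partial W_y$ is therefore at distance $\mu_i+1$ from $B_i$ for some $i\le k$. The sets $B_1,\dots,B_k$ are constant on $\mathcal T_x$. So by (S1) at $x$, this vertex has a neighbour outside $W_x$, which proves (4).

By (4), $\gamma$ changes by at most 1 along each edge of $G[W_x\setminus F]$.

**Slabs.** Let $y$ be principal, of generation $n$. Let $L_i(y)$ be the union of $\partial W_y$ and all sets $Z_z$, where $z$ is principal, is equal to or below $y$, and has generation less than $n+i$. We claim that for each fixed $i$, the sets $L_i(y)$ are uniformly colourable.

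For $i=0$ this is Lemma 10. For the inductive step, consider the principal nodes $z$ of generation $n+i$ at or below $y$. Every path leaving such a region $W_z$ meets $L_i(y)$. So for each $r$, the sets $Z_z\setminus N_r(L_i(y))$ are pairwise at distance greater than $r$. By the induction on levels, their union is $(r,D)$-colourable for some $D=D(r)$. Lemma 8(1) and (2) let us add $N_r(L_i(y))$. This proves the claim.

**Cells.** Fix $r$, take $D$ and the sets $W_y'$ from Corollary 11, and put
$$q=D+3r+2,\qquad Z^\circ=Z_x\setminus N_{2q}(F).$$
By Lemmas 8 and 10, it suffices to show that $Z^\circ$ is $(r,D^*)$-colourable for some $D^*=D^*(r)$. All vertices within distance $2q$ of $Z^\circ$ lie in $W_x\setminus F$.

Let $U_n$ be the union of the sets $W_y'$ over principal nodes $y$ of generation $n$. The sets in this union are pairwise at distance greater than $3r$. Every vertex $v$ within distance $q$ of $Z^\circ$ lies in $U_0$, because $\partial W_y\subseteq N_1(F)$ for each child $y$ of $x$. Such a vertex also satisfies
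$$\gamma(v)>n+D\ \Longrightarrow\ v\in U_n\ \Longrightarrow\ \gamma(v)\ge n.\tag{5}$$
Indeed, if $\gamma(v)>n+D$, then all vertices within distance $D$ of $v$ have $\gamma>n$. By (4), none of them lies on the boundary of a region of generation $n$.

The *index* of $v\in Z^\circ$ is the largest $a$ with $v\in U_{aq}$. For a principal node $y$ of generation $aq$, its *cell* is the set of vertices of $Z^\circ\cap W_y'$ with index $a$. The cells partition $Z^\circ$. By (5), we have $aq\le\gamma\le(a+1)q+D$ on the cell of $y$, so this cell lies in $L_{q+D+1}(y)$. Hence every cell is $(D+4r,D')$-colourable for some $D'=D'(r)$.

**Walls between cells.** Let $\Sigma$ be the union of the sets $\partial W_y'\cap N_r(Z^\circ)$, over principal nodes $y$ whose generation is a positive multiple of $q$. Put $\Pi=Z^\circ\cap N_r(\Sigma)$.

A vertex contributed to $\Sigma$ by a node of generation $n$ lies in $U_n$ and has a neighbour outside $U_n$. By (5), it satisfies $n\le\gamma\le n+D+1$. Since $q-D-1>3r$, two vertices of $\Sigma$ at distance at most $3r$ come from the same generation, and hence from the same node. By Corollary 11, the $r$-components of $\Pi$ therefore have diameter at most $D+2r$.

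Colour each vertex of $\Pi$ by the parity of its index. Colour the rest of each cell by its $(D+4r,D')$-colouring.

Suppose $u,v\in Z^\circ$ lie in different cells and $d(u,v)\le r$. Their indices differ. Say $v$ has the larger index $a$ and lies in the cell of $y$. A shortest $u$–$v$ path meets $\partial W_y'$, so $u,v\in\Pi$. Also
$$\gamma(u)\ge aq-r>(a-1)q+D,$$
so $u$ has index $a-1$ by (5). Thus $u$ and $v$ have different colours.

Every monochromatic $r$-component therefore lies in one cell. By the chain argument of Lemma 8(1), its diameter is at most $D'+2D+6r$. ∎

*Proof of Theorem 3.* Apply Lemma 12 to the root, at scale 1. We obtain $c=c(H)$ such that every finite graph with no 3-fat $H$ minor has a 2-colouring whose monochromatic connected sets have diameter at most $c$.

This extends to connected, locally finite $G$. Given a finite set $X$, choose a finite connected set $X'\supseteq N_{c+1}(X)$. Partition $V(G)$ into connected sets, each containing exactly one vertex of $X'$, and contract them. The resulting finite graph has no 3-fat $H$ minor, since a model would pull back to $G$. Paths of length at most $c$ starting in $X$ are the same in both graphs. So $X$ has a 2-colouring whose monochromatic connected sets have diameter at most $c$ in $G$. Compactness gives such a colouring of $G$.

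Finally, let $G$ have no $K$-fat $H$ minor and let $r\ge K$. Let $G^r$ be the graph that joins distinct vertices at distance at most $r$ in $G$. Suppose $G^r$ has a 3-fat model of $H$. Sets that are required to be far apart are then at distance greater than $2r$ in $G$. Replacing each set $X$ by $N_{\lfloor r/2\rfloor}(X)$ makes it connected in $G$ and leaves these distances greater than $r$. This is a $K$-fat model in $G$, a contradiction.

So $G^r$ has a 2-colouring as above. In $G$, its monochromatic $r$-components have diameter at most $cr$. ∎

**What is not proved here.** We do not settle whether the dimension is bounded independently of $H$ for non-planar $H$, as asked in [9]. Nor do we settle the radius-preserving form of Corollary 2 [10, Conjecture 1.3].
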